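# The sharp threshold for uniqueness and stability in the diffusive Lotka–Volterra predator–prey model

Claude

*Autonomous unpublished manuscript*

**Abstract.** It is a long-standing question whether the classical diffusive predator–prey model with Dirichlet conditions has at most one coexistence state, and whether that state is stable. We show that both assertions are false in every dimension $n\ge2$, and we find the exact threshold. Let $K$ be the product of the two predation coefficients divided by the product of the two self-limitation coefficients. If $K\le 9+6\sqrt3$, a coexistence state is always unique and globally asymptotically stable. If $K>9+6\sqrt3$, there are examples with constant coefficients that have arbitrarily many stable coexistence states, and examples with time-periodic solutions. Multiplicity also occurs in Walker's age-structured model.

## 1. Introduction

Let $\Omega\subset\mathbb R^n$ be a smooth domain. All domains are bounded and connected. Consider

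$$
\begin{aligned}
u_t&=d_1\Delta u+u(\lambda-\alpha_1u-\alpha_2v),\\
v_t&=d_2\Delta v+v(\mu+\beta_2u-\beta_1v),
\end{aligned}
\qquad u=v=0\ \text{ on }\partial\Omega, \tag{1}
$$

with constants $d_i,\alpha_i,\beta_i>0$ and $\lambda,\mu\in\mathbb R$. A *coexistence state* is a steady state with $u,v>0$ in $\Omega$. Put

$$
K=\frac{\alpha_2\beta_2}{\alpha_1\beta_1},\qquad K_*=9+6\sqrt3=19.39\ldots
$$

Rescaling $u,v,t,\lambda,\mu$ gives the usual normal form

$$
\tau u_t=\Delta u+u(\lambda-u-bv),\qquad v_t=\Delta v+v(\mu+cu-v), \tag{2}
$$

where $\tau=d_2/d_1$, $c=\beta_2d_1/(\alpha_1d_2)$ and $bc=K$.

### Previous results

Existence of coexistence states was settled by Blat and Brown [1], Dancer [5] and Li [10]. Walker [16] extended the global bifurcation theory to an age-structured version of (1). Much less is known about uniqueness and stability.

- López-Gómez and Pardo [12] proved uniqueness for $n=1$.
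- Dancer, López-Gómez and Ortega [6] proved uniqueness among radial states on balls and annuli, and nondegeneracy of the radial state.
- For (2) with $\tau=1$ and $\lambda=\mu$, Cantrell, Cosner and Hutson [2] proved global stability when $b(1+c)<1$. Huang, Li and Shi [9] proved local stability of the state with $u/v$ constant when $b<1$. They record uniqueness and global stability for $\lambda\ne\mu$ as open.
- Lou and Xin [13] recently found Hopf bifurcations in a one-dimensional Neumann problem whose reaction coefficients depend on $x$.

See [11] for a recent treatment of uniqueness in heterogeneous models. To my knowledge, no example of (1) with two coexistence states, or with a nonconstant positive periodic solution, was known.

### New results

**Theorem 1.** Let $n\ge1$ and $K\le K_*$. Then (1) has at most one coexistence state. If it exists, it is linearly stable. It attracts in $C^1(\bar\Omega)^2$ every solution whose two initial components are continuous, nonnegative and nonzero. The same holds if $\lambda,\mu\in C^\infty(\bar\Omega)$, and also for Neumann conditions.

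**Theorem 2.** Let $n\ge2$ and $N\ge1$, and fix any $\alpha_i,\beta_i$ with $K>K_*$. For all sufficiently large $d_1/d_2$:

**(a)** There are constants $\lambda,\mu$ and a smooth domain $\Omega\subset\mathbb R^n$ for which (1) has at least $N$ linearly stable coexistence states.

**(b)** There are a constant $\lambda$ and a smooth domain $\Omega\subset\mathbb R^n$ for which a coexistence state undergoes a Hopf bifurcation as $\mu$ varies. In particular, unstable coexistence states and nonconstant positive time-periodic solutions occur.

In both cases $\Omega$ can be obtained from any smooth domain, prescribed in advance, by removing finitely many disjoint closed balls of arbitrarily small total volume. If $n\ge3$, it can instead be chosen star-shaped. The same conclusions hold for (2) with equal diffusion rates ($\tau=1$), $b=K/c$ and all large $c$.

Thus, for given interaction coefficients and $n\ge2$, each of uniqueness, linear stability and global attraction holds for all domains, diffusion rates and growth rates **if and only if**

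$$
\alpha_2\beta_2\le(9+6\sqrt3)\,\alpha_1\beta_1 .
$$

Walker's age-structured system [16] is

$$
\begin{aligned}
\partial_au-\Delta u&=-(\alpha_1u+\alpha_2v)u, & u(0)&=\eta\int_0^{a_m}b_1(a)u(a)\,da,\\
\partial_av-\Delta v&=-(\beta_1v-\beta_2u)v, & v(0)&=\xi\int_0^{a_m}b_2(a)v(a)\,da,
\end{aligned} \tag{3}
$$

with Dirichlet conditions on $\partial\Omega$.

**Theorem 3.** Let $n\ge2$, $N\ge1$, $K>K_*$ and $a_m>0$. Let $b_1,b_2\in L^\infty(0,a_m)$ be nonnegative and nonzero. There are coefficients $\alpha_i,\beta_i$ with ratio $K$, numbers $\eta,\xi>0$ and a smooth domain for which (3) has at least $N$ solutions with both components nonnegative and nonzero.

We do not decide whether multiplicity occurs on convex domains or on simply connected planar domains.

### Method

Theorem 1 uses a Lyapunov functional that vanishes to third order at the steady state. It combines two ideas from competition systems: the $L^3$ estimates of He and Ni [8], and the weighted functionals of Ni, Shi and Wang [14].

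For Theorem 2 we split the predators into nearly isolated subpopulations with profiles $\varphi_i$. These compete through the prey. Subpopulation $i$ depletes the prey with weight $\varphi_i$, but its growth rate samples the prey with weight $\varphi_i^2$. It can therefore harm a rival more than itself. Profiles that give equality in the cubic inequality behind Theorem 1 achieve this as soon as $K>K_*$.

The use of deep potential wells and of the shape of the domain to realize finite-dimensional dynamics is in the spirit of [15, 7]. The replacement of a potential by small holes is due to Cioranescu and Murat [3].

## 2. Proof of Theorem 1

The constant comes from the identity

$$
K_*=\min_{\kappa>1}\frac{(1+\kappa^3)^2}{\kappa^2(\kappa-1)^2}. \tag{4}
$$

Indeed, with $w=\kappa+\kappa^{-1}-2>0$, the quotient equals $w^2+6w+9+4/w$. This convex function has its minimum $9+6\sqrt3$ at $w=\sqrt3-1$. Let $\kappa_*$ be the minimizer in (4). By homogeneity, $K\le K_*$ implies

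$$
\mathcal C(X,Y):=|X|^3+|Y|^3+\sqrt K\,XY(|X|-|Y|)\ge0\qquad(X,Y\in\mathbb R). \tag{5}
$$

Rescale $v$ so that $\alpha_2/\alpha_1=\beta_2/\beta_1=\sqrt K$. Let $(u_*,v_*)$ be a coexistence state and $(u,v)$ a solution as in the theorem. Set

$$
\rho_1=u/u_*,\quad \rho_2=v/v_*,\quad \phi=u-u_*,\quad \psi=v-v_*.
$$

For $t>0$ the $\rho_i$ are smooth and positive on $\bar\Omega$, by parabolic regularity and Hopf's lemma. They satisfy

$$
\begin{aligned}
u_*^2\,\partial_t\rho_1&=d_1\operatorname{div}(u_*^2\nabla\rho_1)-\alpha_1uu_*(\phi+\sqrt K\psi),\\
v_*^2\,\partial_t\rho_2&=d_2\operatorname{div}(v_*^2\nabla\rho_2)-\beta_1vv_*(\psi-\sqrt K\phi).
\end{aligned} \tag{6}
$$

Define

$$
h(\rho)=\frac{(\rho-1)|\rho-1|}{\rho},\qquad H(\rho)=\int_1^\rho h,\qquad
\mathcal E=\int_\Omega\Big(\frac{u_*^2}{\alpha_1}H(\rho_1)+\frac{v_*^2}{\beta_1}H(\rho_2)\Big).
$$

Both $H$ and $h'(\rho)=|1-\rho^{-2}|$ are positive for $\rho\ne1$, and $H(0+)=\infty$. Moreover, $uu_*h(\rho_1)=\phi|\phi|$ and $vv_*h(\rho_2)=\psi|\psi|$. Multiplying (6) by $h(\rho_1)/\alpha_1$ and $h(\rho_2)/\beta_1$ and integrating gives

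$$
\mathcal E'=-\int_\Omega\Big(\frac{d_1}{\alpha_1}u_*^2h'(\rho_1)|\nabla\rho_1|^2+\frac{d_2}{\beta_1}v_*^2h'(\rho_2)|\nabla\rho_2|^2+\mathcal C(\phi,\psi)\Big)\le0. \tag{7}
$$

The boundary terms vanish for either boundary condition.

**Global attraction.** Comparison with logistic equations bounds first $u$ and then $v$. So the orbit is precompact in $C^1(\bar\Omega)^2$ for $t\ge1$, and its $\omega$-limit set is nonempty and invariant.

By Fatou's lemma, $\mathcal E$ is finite on this set, so no component of a limit point vanishes identically. Invariance and Hopf's lemma then show that, for every limit point, $\rho_1$ and $\rho_2$ are positive on $\bar\Omega$. Hence $\mathcal E$ is $C^1$-continuous at these points and is constant on the $\omega$-limit set.

Along an orbit in this set, (5) and (7) force $\rho_1,\rho_2$ to be independent of $x$. At any fixed $x\in\Omega$, (6) becomes

$$
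\dot u=-\alpha_1u(\phi+\sqrt K\psi),\qquad \dot v=-\beta_1v(\psi-\sqrt K\phi).
$$

Volterra's function $\alpha_1^{-1}(u-u_*\log u)+\beta_1^{-1}(v-v_*\log v)$ has derivative $-\phi^2-\psi^2$. Hence $\rho_i(t)\to1$, and the constant value of $\mathcal E$ is $0$. This proves $(u,v)\to(u_*,v_*)$. Uniqueness follows.

**Linear stability.** Write a real solution of the linearized system as $(\phi,\psi)=(u_*p,v_*q)$, and set

$$
\mathcal E_0=\frac13\int_\Omega\big(\alpha_1^{-1}u_*^2|p|^3+\beta_1^{-1}v_*^2|q|^3\big).
$$

Multiplying the linearization of (6) by $|p|p/\alpha_1$ and $|q|q/\beta_1$ gives (7) for $\mathcal E_0$, with $2|p||\nabla p|^2$ and $2|q||\nabla q|^2$ in place of $h'(\rho_i)|\nabla\rho_i|^2$.

An eigenvalue $\sigma$ with $\operatorname{Re}\sigma\ge0$ gives a nonzero real solution such that $\mathcal E_0(t+t_0)=e^{3t_0\operatorname{Re}\sigma}\mathcal E_0(t)$ for some $t_0>0$. Since $\mathcal E_0$ is nonincreasing, it is a positive constant. So $p,q$ do not depend on $x$. At a fixed $x$ they then solve a linear planar system with negative trace and positive determinant, and hence decay. This is a contradiction. ∎

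## 3. Two perturbation lemmas

The proof of Theorem 2 passes through three singular limits. We treat them in one framework.

Let $D\subset\mathbb R^n$ be bounded and open, with $n\ge2$, and put $p=n$. A *Green operator* is a real, compact, self-adjoint, positive semidefinite operator $R$ on $L^2(D)$ that is bounded from $L^p$ to $L^\infty$. It need not be injective. Dirichlet inverses on subsets of $D$ are extended by zero.

We write $R_j\to R$ if the convergence holds in the operator norm of $L^2$ and the norms $L^p\to L^\infty$ are uniformly bounded. We use three facts.

- Since $\|f\|_{2p}\le\|f\|_2^{1/p}\|f\|_\infty^{1-1/p}$, Green operators are compact from $L^p$ to $L^{2p}$, and $R_j\to R$ implies norm convergence between these spaces.
- By duality and interpolation, $R$ maps $L^q$ to $L^r$ when $1\le q\le p$ and $1/r=1/q-1/p$. So $L^2$ solutions of $\zeta=R(J\zeta)$ with $J\in L^\infty$ are bounded.
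- For norm convergence in $L^2$ it suffices that, along every subsequence,

$$
f_j\rightharpoonup f\text{ in }L^2\quad\Longrightarrow\quad R_jf_j\to Rf\text{ in }L^2. \tag{8}
$$

A *system* is a triple $(R,F,\tau)$. Here $R=\operatorname{diag}(R^1,R^2)$ is a pair of Green operators and $\tau\ge0$. The map $F(x,z,s)\in\mathbb R^2$ is a polynomial of degree at most two in $(z,s)\in\mathbb R^2\times\mathbb R$, with coefficients in $L^\infty(D)$. If $\tau=0$, we require $F^1$ to be independent of $z^1$. With $T=\operatorname{diag}(\tau,1)$, the triple stands for

$$
Tz_t+R^{-1}z=F(z,s).
$$

Systems *converge* if their Green operators and their $\tau$ converge and the coefficients of $F$ converge in $L^\infty$.

An *equilibrium* is a solution $z\in X=L^{2p}(D)^2$ of $z=RF(z,s)$. Its *eigenvalues* are the $\sigma\in\mathbb C$ for which

$$
E(\sigma)=I-R\big(F_z(z,s)-\sigma T\big)
$$

is not injective on the complexification of $X$. The equilibrium is *stable* if it has no eigenvalue with $\operatorname{Re}\sigma\ge0$. An eigenvalue is *simple* if $\ker E(\sigma)=\mathbb C\zeta$ and $RT\zeta\notin\operatorname{ran}E(\sigma)$.

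For differential equations these notions do not depend on how bounded linear terms are divided between $R^{-1}$ and $F$. When $\tau>0$, they are the usual notions of linear stability and algebraic simplicity.

Suppose that $0$ is not an eigenvalue and that $\sigma$ is simple. Choose a functional $\ell$ with $\ell(\zeta)=1$, and consider

$$
z-RF(z,s)=0,\qquad E(\sigma)\zeta=0,\qquad \ell(\zeta)=1. \tag{9}
$$

The derivative of (9) in $(z,\zeta,\sigma)$ is Fredholm of index zero, and the hypotheses say that it is injective. So (9) defines a local branch $(z(s),\zeta(s),\sigma(s))$. Conversely, if $0$ is not an eigenvalue, invertibility of this derivative implies that $\sigma$ is simple.

We call $(z,s)$ a *Hopf point* if

- some $i\omega$ with $\omega>0$ is a simple eigenvalue;
- $ik\omega$ is not an eigenvalue for $k=0,2,3,\dots$;
- the branch through $i\omega$ has $\operatorname{Re}\sigma'(s)\ne0$.

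**Lemma 4 (persistence).** Let $\mathcal S_j\to\mathcal S$. If $z$ is a stable equilibrium of $\mathcal S$, then for large $j$ the system $\mathcal S_j$ has stable equilibria $z_j\to z$ at the same value of $s$. If $(z,s)$ is a Hopf point of $\mathcal S$, then $\mathcal S_j$ has Hopf points $(z_j,s_j)\to(z,s)$. The convergence is in $X$, and the $z_j$ are bounded in $L^\infty$.

*Proof.* The maps in (9) converge in $C^1$ on bounded sets. The implicit function theorem gives equilibria $z_j\to z$. They are uniformly bounded by the $L^p\to L^\infty$ estimate.

In the Hopf case the same theorem gives branches of simple eigenvalues $\sigma_j(\cdot)\to\sigma(\cdot)$ in $C^1$. Hence there are $s_j\to s$ with $\sigma_j(s_j)=i\omega_j\to i\omega$ and $\operatorname{Re}\sigma_j'(s_j)\ne0$.

Stability and nonresonance now follow from this claim: *if $\sigma_j$ is an eigenvalue at $(z_j,s_j)$ with $\operatorname{Re}\sigma_j\ge0$, then a subsequence converges to an eigenvalue at $(z,s)$.*

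The matrices $J_j=\partial_zF_j(z_j,s_j)$ are uniformly bounded and converge in measure. Take eigenfunctions with $\|\zeta_j\|_2=1$, and write $\zeta_j=R_jf_j$ with $f_j=(J_j-\sigma_jT_j)\zeta_j$. Then

$$
\|R_j^{1/2}f_j\|_2^2+\sigma_j\langle T_j\zeta_j,\zeta_j\rangle=\langle J_j\zeta_j,\zeta_j\rangle=O(1).
$$

Since $\operatorname{Re}\sigma_j\ge0$, both terms on the left are bounded. The operators $R_j^{1/2}$ converge in norm to a compact operator, so along a subsequence $\zeta_j\to\zeta$ in $L^2$.

If $\sigma_j$ is bounded, we pass to the limit in the eigenvalue equation. If $|\sigma_j|\to\infty$, then $\langle T\zeta,\zeta\rangle=0$. This forces $\tau=0$, $\zeta^2=0$ and $\|\zeta^1\|_2=1$. Along a further subsequence, $\tau_j\sigma_j\to\hat\sigma$ with $\operatorname{Re}\hat\sigma\ge0$. The first equation becomes $\zeta^1=-\hat\sigma R^1\zeta^1$, which is impossible because $R^1$ is positive semidefinite. ∎

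**Lemma 5 (positivity).** Let $R_j\to R$, where $R_j=A_j^{-1}$ and $A_j$ is a positive definite, symmetric, second-order elliptic Dirichlet operator on a connected open set $U_j\subset D$. Suppose that

$$
w_j=R_j(f_jw_j),\qquad w_j\to w\ \text{ and }\ f_j\to f\text{ in }L^2,\qquad \sup_j\|f_j\|_\infty<\infty,
$$

where $w\ge0$ and $w\ne0$. Assume:

**(P)** There are no $\nu\ge0$ and nonzero $\psi\ge0$ with $\psi=R((f-\nu)\psi)$ and $\int\psi w=0$.

Then $w_j>0$ in $U_j$ for large $j$. Condition (P) is automatic if $w>0$ almost everywhere in $D$.

*Proof.* For large $j$, zero is an eigenvalue of $A_j-f_j$. Its lowest eigenvalue is therefore $-\nu_j$ with $0\le\nu_j\le\|f_j\|_\infty$. Let $\psi_j>0$ be the normalized principal eigenfunction. Since $\psi_j=R_j((f_j-\nu_j)\psi_j)$, the $\psi_j$ are precompact in $L^2$.

If $\nu_j>0$ along a subsequence, then $\psi_j\perp w_j$, and a limit contradicts (P). So $\nu_j=0$ for large $j$, and $w_j$ is a multiple of $\psi_j$. The multiple is positive because $w_j\to w$. ∎

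## 4. The finite-dimensional model

Fix $K>K_*$ and a smooth domain $D\subset\mathbb R^n$, $n\ge2$. A *configuration* consists of the following data.

1. Smooth domains $P_1,\dots,P_m$ with disjoint closures contained in $D$. Put $P=\bigcup P_i$.
2. Functions $\varphi_i\in C^\infty(\bar P_i)$, positive in $P_i$ and zero on $\partial P_i$, with $\Delta\varphi_i/\varphi_i\in C^\infty(\bar P_i)$. They are extended by zero.
3. A function $\theta\in C^\infty(\bar D)$, zero on $\partial D$, with $0<\theta\le1$ in $D$, $\{\theta=1\}=\bar P$ and $W:=\Delta\theta/\theta\in C^\infty(\bar D)$.

The Dirichlet operator $-\Delta+W$ on $D$ has principal eigenvalue $0$. Hence $L=-\Delta+W+\theta$ is positive definite. Put $G=L^{-1}$. The *matrix of the configuration* is

$$
M_{ij}=\frac{\delta_{ij}\int\varphi_i^3+K\int\varphi_i^2\,G\varphi_j}{\int\varphi_i^2}. \tag{10}
$$

**Lemma 6.** Let $\pi$ be a permutation of $\{1,\dots,m\}$ without fixed points, let $S_{ij}=\delta_{\pi(i),j}$, and let $\kappa>1$. Then

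$$
M^\kappa=I+\frac{K\kappa^2}{(1+\kappa^3)^2}\big(2\kappa I+S+\kappa^2S^{-1}\big)
$$

is a limit of matrices of configurations.

*Proof.* **Step 1: step functions.** Choose balls $B_1,\dots,B_m$ of the same radius $r$, with disjoint closures in $D$. Let $B$ be their union. Split $B_i$ into a concentric ball $B_i'$ of volume $\ell$ and a shell $B_i''$ of volume $\kappa^3\ell$. Set

$$
f_i=\kappa\,1_{B_i'}+\kappa^{-1}1_{B_{\pi(i)}''}.
$$

Then $f_if_j=0$ almost everywhere for $i\ne j$. Let $\Pi$ be the operator that averages over each $B_i$. Direct calculation gives

$$
\int f_i^2=\ell(\kappa^2+\kappa),\qquad \int f_i^3=\ell(1+\kappa^3),
$$

$$
\int f_i^2\,\Pi f_j=\frac{\ell\kappa^2}{1+\kappa^3}\big(2\kappa I+S+\kappa^2S^{-1}\big)_{ij}.
$$

So (10), evaluated with $(f_i,\Pi)$ in place of $(\varphi_i,G)$, equals $\frac{1+\kappa^3}{\kappa^2+\kappa}M^\kappa$. The scalar factor can be removed at the end by multiplying all profiles by one constant.

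Let $G_B=(1-\Delta)^{-1}$ with Neumann conditions on $B$. Then $\|G_B-\Pi\|_{L^2\to L^2}=O(r^2)$, so replacing $\Pi$ by $G_B$ changes the matrix by $O(r^2)$. It remains to fix $r$ and approximate the matrix of $(f_i,G_B)$.

**Step 2: configurations.** Let $\delta>0$ be small. By Vitali's covering theorem, $f_i$ is within $\delta$ in $L^4$ of a smooth function $\chi_i\ge0$ supported in finitely many closed balls in $B$. All these balls, for all $i$, can be taken disjoint.

Join the balls with the same index into a chain, using disjoint smooth arcs in $D$ that meet the balls only at their endpoints. The arcs can be drawn one at a time, because finitely many disjoint chains do not disconnect $D$. This is where $n\ge2$ is essential.

Let the $P_i$ be thin smooth neighbourhoods of the chains, with disjoint closures in $D$ and $|P\setminus B|<\delta$. Set $\varphi_i=\chi_i+\delta e_i$, where $e_i$ is the principal Dirichlet eigenfunction of $P_i$ with maximum $1$. Then $\Delta\varphi_i/\varphi_i$ is constant near $\partial P_i$.

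Choose $\chi\in C_c^\infty(D;[0,1])$ equal to $1$ on $\bar B\cup\bar P$, with $|\operatorname{supp}\chi\setminus B|<2\delta$. Choose $\varrho\in C^\infty(\bar D;[0,1])$ vanishing exactly on $\bar P$. Let $e$ be the principal eigenfunction of $D$ with maximum $1$, and put

$$
\theta=\chi(1-\delta\varrho)+(1-\chi)\delta e.
$$

These data form a configuration. As $\delta\to0$, we have $\varphi_i\to f_i$ in $L^4$, $\theta\to1$ uniformly on $B$, and $\int_{D\setminus B}\theta\to0$.

**Step 3: convergence.** The function $q=(G\varphi_j)/\theta$ lies in $C^1(\bar D)$ and solves $-\operatorname{div}(\theta^2\nabla q)+\theta^3q=\varphi_j$. Since $\theta$ vanishes on $\partial D$,

$$
\int_D\big(\theta^2\nabla q\cdot\nabla\zeta+\theta^3q\zeta\big)=\int_D\varphi_j\zeta\qquad\text{for all }\zeta\in C^1(\bar D). \tag{11}
$$

Taking $\zeta=q$ and using $\theta=1$ on $P$ gives

$$
\int_D\big(\theta^2|\nabla q|^2+\theta^3q^2\big)\le\|\varphi_j\|_2^2.
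$$

So $q$ is bounded in $H^1(B)$ and in $L^2(P)$. For fixed $\zeta$, the contribution of $D\setminus B$ to (11) tends to zero by Cauchy–Schwarz. Hence $q\rightharpoonup G_Bf_j$ in $H^1(B)$. Since $\varphi_i^2\to f_i^2$ in $L^2(D)$,

$$
\int\varphi_i^2\,G\varphi_j=\int_B\varphi_i^2q+\int_{P\setminus B}\varphi_i^2q\longrightarrow\int f_i^2\,G_Bf_j.
$$

The other integrals in (10) clearly converge. ∎

We now consider the competition system

$$
\dot y_i=y_i\big(r_i+s-(My)_i\big),\qquad i=1,\dots,m. \tag{12}
$$

**Lemma 7.** **(a)** For every $N$ there are a configuration and $r\in\mathbb R^m$ such that (12), with $s=0$, has at least $N$ linearly stable equilibria in $[0,\infty)^m\setminus\{0\}$.

**(b)** There are a configuration and $r\in\mathbb R^m$ such that (12) has a Hopf point in $(0,\infty)^m$.

*Proof.* Both properties survive small changes of $M$. In (a), the perturbed equilibria keep the same zero coordinates, since the coordinate subspaces are invariant. By Lemma 6 it therefore suffices to treat $M=M^\kappa$.

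(a) Take $m=2k$ and $\kappa=\kappa_*$, and let $\pi$ be a product of $k$ disjoint transpositions. Then $M$ is block diagonal, with blocks

$$
\begin{pmatrix}a&a'\\a'&a\end{pmatrix},\qquad a>0,\qquad a'-a=\frac K{K_*}-1>0.
$$

Take all $r_i=1$. Each block has the equilibria $(1/a,0)$ and $(0,1/a)$, with eigenvalues $-1$ and $1-a'/a<0$. This gives $2^k$ stable equilibria.

(b) Take $m$ odd and $\pi(i)=i+1$ modulo $m$. The Fourier vectors $\mathbf e_l=(e^{2\pi ilj/m})_j$ are eigenvectors of $M^\kappa$, with distinct eigenvalues

$$
\nu_l=1+\frac{K\kappa^2}{(1+\kappa^3)^2}\big(2\kappa+e^{2\pi il/m}+\kappa^2e^{-2\pi il/m}\big).
$$

The smallest real part is attained exactly by the nonreal conjugate pair $l=(m\pm1)/2$. It equals

$$
1-\frac{K\kappa^2}{(1+\kappa^3)^2}\Big((1+\kappa^2)\cos\frac\pi m-2\kappa\Big).
$$

Since $K>K_*$, we can fix $m\ge3$ so large that this is negative at $\kappa_*$. It tends to $1$ as $\kappa\to\infty$. Let $\kappa_0$ be its first zero above $\kappa_*$, and fix $l=(m-1)/2$.

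Put $y_j(\delta)=1+2\delta\cos(2\pi j/m)$. For $(\kappa,\delta)$ near $(\kappa_0,0)$, let $\nu(\kappa,\delta)$ be the eigenvalue of $\operatorname{diag}(y(\delta))M^\kappa$ that continues $\nu_l$. This matrix maps $\mathbf e_k$ to $\nu_k(\mathbf e_k+\delta\mathbf e_{k+1}+\delta\mathbf e_{k-1})$. Second-order perturbation theory gives

$$
\nu(\kappa,\delta)=\nu_l+\delta^2\sum_\pm\big(\nu_{l\pm1}^{-1}-\nu_l^{-1}\big)^{-1}+O(\delta^3).
$$

At $\kappa_0$, the numbers $\nu_l$ and $\nu_{l+1}$ are purely imaginary, while $\operatorname{Re}\nu_{l-1}>0$. So the coefficient of $\delta^2$ has positive real part. For $\kappa$ slightly below $\kappa_0$ there is therefore a small $\delta>0$ with

$$
\operatorname{Re}\nu(\kappa,\delta)=0,\qquad \partial_\delta\operatorname{Re}\nu(\kappa,\delta)>0.
$$

All eigenvalues outside this conjugate pair still have positive real part.

Set $r=M^\kappa y(\delta)$. Since $M^\kappa\mathbf 1=\nu_0\mathbf 1$, system (12) has the equilibrium

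$$
y=y(\delta)+\frac s{\nu_0}\mathbf 1=\Big(1+\frac s{\nu_0}\Big)\,y\Big(\frac\delta{1+s/\nu_0}\Big),
$$

with Jacobian $-\operatorname{diag}(y)M^\kappa$. At $s=0$, the real part of the critical pair has derivative $\delta\nu_0^{-1}\partial_\delta\operatorname{Re}\nu>0$. This is a Hopf point. ∎

## 5. The predator–prey system with a potential

**Proposition 8.** Let $D\subset\mathbb R^n$ be a smooth domain, $n\ge2$, and let $K>K_*$ and $N\ge1$. Let $\tau(c)>0$ have a finite limit $\tau_\infty$ as $c\to\infty$. For every large $c$ there are constants $\lambda,\mu$ and a positive $V\in C^\infty(\bar D)$ such that the Dirichlet problem on $D$ for

$$
\begin{aligned}
\tau(c)u_t-\Delta u+Vu&=u\big(\lambda-u-(K/c)v\big),\\
v_t-\Delta v+Vv&=v(\mu+cu-v)
\end{aligned} \tag{13}
$$

has at least $N$ stable coexistence states. For another choice of $\lambda$ and $V$, it has a coexistence state that is a Hopf point with respect to $\mu$.

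*Proof.* Fix a configuration and $r$ from either part of Lemma 7. Regard $r$ as the function equal to $r_i$ on $P_i$ and to zero elsewhere.

**Step 1: small predator populations.** Let $\mathcal H$ be the Dirichlet operator on $P$ that equals $-\Delta+\Delta\varphi_i/\varphi_i$ on $P_i$. It is nonnegative, and its kernel is spanned by the $\varphi_i$. Let $Q$ be the orthogonal projection onto this kernel. Consider the Dirichlet problem

$$
\begin{aligned}
\varepsilon\tau_\infty\phi_t+L\phi&=-K\theta v &&\text{in }D,\\
v_t+\varepsilon^{-1}\mathcal Hv&=v(r+s+\phi-v)&&\text{in }P.
\end{aligned} \tag{14}
$$

In the notation of Section 3, it has

$$
R_\varepsilon=\operatorname{diag}\big(G,(1+\varepsilon^{-1}\mathcal H)^{-1}\big),\qquad F=\big(-K\theta v,\ v(1+r+s+\phi-v)\big).
$$

We have

$$
(1+\varepsilon^{-1}\mathcal H)^{-1}-Q=\varepsilon(\mathcal H+\varepsilon)^{-1}(I-Q).
$$

This is $O(\varepsilon)$ on $L^2$ and, by elliptic regularity, from $L^p$ to $L^\infty$. So (14) converges to the system $(\operatorname{diag}(G,Q),F,0)$ as $\varepsilon\to0$.

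In the limit system, $v=\sum y_i\varphi_i$ and $\phi=-KGv$. By (10),

$$
Q\big[v(r+s+\phi-v)\big]=\sum_i y_i\big(r_i+s-(My)_i\big)\varphi_i.
$$

The same elimination applies to the eigenvalue equation and to $E(\sigma)\zeta'=RT\zeta$. So the equilibria, eigenvalues and Hopf points of the limit system are exactly those of (12). Lemma 4 transfers the states of Lemma 7 to (14) for small $\varepsilon$.

We next determine their signs. On $P_i$ we have $(\mathcal H-\varepsilon f_\varepsilon)v_\varepsilon=0$, where $f_\varepsilon=r+s_\varepsilon+\phi_\varepsilon-v_\varepsilon$ is uniformly bounded. For small $\varepsilon$, the second eigenvalue of $\mathcal H-\varepsilon f_\varepsilon$ on $P_i$ is positive. The first equals

$$
-\varepsilon\frac{\int f_\varepsilon\varphi_i^2}{\int\varphi_i^2}+O(\varepsilon^2)=\varepsilon\big((My)_i-r_i-s+o(1)\big).
$$

If $y_i>0$, then $v_\varepsilon|_{P_i}$ is a principal eigenfunction close to $y_i\varphi_i$, so it is positive. If $y_i=0$, stability in (12) gives $(My)_i-r_i-s>0$. Thus:

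$$
\text{on each }P_i,\text{ either }v_\varepsilon>0,\text{ or }v_\varepsilon=0\text{ and }\mathcal H-\varepsilon f_\varepsilon\text{ is positive definite.} \tag{15}
$$

The first alternative occurs for at least one $i$.

Fix such an $\varepsilon$. Choose $g\in C_c^\infty(D)$ with $g=-\Delta\varphi_i/\varphi_i+\varepsilon r_i$ on $P_i$. After multiplying $\phi,v,s$ by $\varepsilon$ and dividing time by $\varepsilon$, (14) becomes

$$
\begin{aligned}
\tau_\infty\phi_t+L\phi&=-K\theta v&&\text{in }D,\\
v_t-\Delta v&=v(g+s+\phi-v)&&\text{in }P.
\end{aligned} \tag{16}
$$

**Step 2: large $c$.** Put

$$
\theta_c=\theta+\frac g{1+c},\qquad W_c=\frac{\Delta\theta_c}{\theta_c},\qquad V=\lambda-\theta_c+W_c,\qquad \mu=\lambda-1-c+s.
$$

Since $g$ has compact support, $\theta_c>0$ in $D$ for large $c$, and $W_c\to W$ uniformly. Fix $\lambda$ so large that $V>0$ on $\bar D$ for all large $c$. The substitution $u=\theta_c+\phi/c$ turns (13) exactly into

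$$
\begin{aligned}
\tau(c)\phi_t+L\phi&=(W+\theta-W_c-\theta_c)\phi-K\theta_cv-c^{-1}\phi(\phi+Kv),\\
v_t-\Delta v+(1+c)(1-\theta)v&=v(g-W_c+s+\phi-v).
\end{aligned} \tag{17}
$$

We claim that $R_c^2=(-\Delta+(1+c)(1-\theta))^{-1}$ converges to $(-\Delta_P)^{-1}$. The maximum principle dominates $R_c^2$ by $(-\Delta_D)^{-1}$, which gives the uniform $L^p\to L^\infty$ bound.

If $f_c\rightharpoonup f$, then $w_c=R_c^2f_c$ is bounded in $H_0^1(D)$, and $\int(1-\theta)w_c^2\to0$. Every limit of $w_c$ vanishes outside $\bar P$ and so belongs to $H_0^1(P)$. Testing with $C_c^\infty(P)$ identifies it as $(-\Delta_P)^{-1}f$. This proves (8) and the claim.

Since $W=0$ on $P$, system (17) converges to (16). Lemma 4 gives the required stable equilibria, or the Hopf point, for all large $c$.

It remains to check positivity. For $v_c$ we apply Lemma 5 to the second equation of (17). A function $\psi$ violating (P) would be supported in $\bar P$ and would vanish on every $P_i$ where $v>0$. By (15) it would also vanish on the other $P_i$. So (P) holds, and $v_c>0$ in $D$.

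For the prey, we have $-\Delta u_c=(\theta_c-W_c-u_c-Kv_c/c)u_c$ and $u_c\to\theta>0$. Lemma 5 gives $u_c>0$. ∎

## 6. Proof of Theorem 2

We work with (2). For fixed $\alpha_i,\beta_i$ we take $\tau(c)=\beta_2/(\alpha_1c)$, so that large $c$ means large $d_1/d_2$. For equal diffusion rates we take $\tau(c)=1$.

Fix a large $c$ and a system (13) from Proposition 8. The potential $V$ is the same in both equations, so it can be produced by the shape of the domain.

### Perforated domains

Let $D$ be the prescribed domain. Let $Q_k$ be the closed cubes of a grid of side $2h$ that lie in $D$, and let $B_k$ be the open ball inscribed in $Q_k$. Remove from $B_k$ a concentric closed ball whose capacity relative to $B_k$ is $\int_{Q_k}V$. This is possible because $n\ge2$. Call the resulting smooth domain $\Omega_h$. We recall the proof from [3] that

$$
(-\Delta_{\Omega_h})^{-1}\to(-\Delta_D+V)^{-1}\qquad(h\to0). \tag{18}
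$$

The uniform $L^p\to L^\infty$ bound follows from the maximum principle.

Let $\chi_h$ be the continuous function that is $0$ on the holes, $1$ outside the $B_k$, and harmonic in between. Then $\|\nabla\chi_h\|_2^2\le\int V$. Poincaré's inequality in each $B_k$ gives $\|1-\chi_h\|_2=O(h)$. So $\chi_h\rightharpoonup1$ in $H^1(D)$, and the volume of the holes tends to zero.

For $\psi\in H_0^1(\Omega_h)$, integration by parts gives

$$
\int\nabla\chi_h\cdot\nabla\psi=\sum_k\Big(\int_{Q_k}V\Big)\frac1{|\partial B_k|}\int_{\partial B_k}\psi=\int_DV\psi+o(1)\|\nabla\psi\|_2. \tag{19}
$$

The last step uses the Poincaré and trace inequalities: the means of $\psi$ over $\partial B_k$ and over $Q_k$ differ by at most $Ch^{1-n/2}\|\nabla\psi\|_{L^2(Q_k)}$.

Let $f_h\rightharpoonup f$ and $w_h=(-\Delta_{\Omega_h})^{-1}f_h$. Along a subsequence, $w_h\rightharpoonup w$ in $H_0^1(D)$. Testing with $\chi_h\zeta$, where $\zeta\in C_c^\infty(D)$, gives

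$$
\int\chi_h\nabla w_h\cdot\nabla\zeta+\int\nabla\chi_h\cdot\nabla(\zeta w_h)-\int w_h\nabla\chi_h\cdot\nabla\zeta=\int f_h\chi_h\zeta.
$$

By (19), the limit is the weak form of $(-\Delta+V)w=f$. This proves (8), and hence (18).

Consequently, the constant-coefficient system (2) on $\Omega_h$ converges to (13). For small $h$, Lemmas 4 and 5 give $N$ stable coexistence states, or a coexistence state that is a Hopf point.

### Star-shaped domains

Let $n\ge3$, and apply Proposition 8 on the unit ball $D\subset\mathbb R^{n-1}$. Put

$$
\ell_h(x)=(1+h^2V(x))^{-1/2},\qquad \Omega_h=\Big\{(x,x_n):x\in D,\ |x_n|<\frac{\pi h}2\ell_h(x)\Big\}.
$$

Consider (2) on $\Omega_h$, with growth rates $\lambda+h^{-2}$ and $\mu+h^{-2}$. In the variable $y=x_n/h$, the domain lies in the cylinder $Z=D\times(-\pi/2,\pi/2)$. The system then has the right-hand side of (13), with $-\Delta+V$ replaced by the Dirichlet operator

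$$
A_h=-\Delta_x-h^{-2}(\partial_y^2+1).
$$

Let $e(y)=\sqrt{2/\pi}\cos y$, and let $\Pi_e$ be the orthogonal projection onto $e$. We claim that

$$
A_h^{-1}\to(-\Delta_D+V)^{-1}\otimes\Pi_e. \tag{20}
$$

The semigroup $e^{-tA_h}$ is dominated by the product semigroup on $Z$. For $h\le1$, the $L^p\to L^\infty$ norm of the latter is at most

$$
Ce^{-\gamma t}\,t^{-(n-1)/(2p)}\big(1+t^{-1/(2p)}\big),
$$

with $C,\gamma>0$ independent of $h$. This is integrable in $t$, which gives the uniform bound.

Let $f_h\rightharpoonup f$ and $w_h=A_h^{-1}f_h$. The energy identity bounds $w_h$ in $H_0^1(Z)$ and gives $\int(|\partial_yw_h|^2-w_h^2)=O(h^2)$. So every limit has the form $w(x)e(y)$.

The function $e_h=e(y/\ell_h(x))$ satisfies $-h^{-2}(\partial_y^2+1)e_h=Ve_h$ and $\nabla_xe_h=O(h^2)$. Testing with $\zeta(x)e_h$, where $\zeta\in C_c^\infty(D)$, gives $(-\Delta+V)w=\int fe\,dy$ in the limit. This proves (20).

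For small $h$ we have $\ell_h-x\cdot\nabla\ell_h>0$. So $\Omega_h$ is star-shaped, with a continuous positive radial function. Approximating that function from below by smooth functions gives smooth star-shaped domains that exhaust $\Omega_h$. For fixed $h$, their Green operators converge to $A_h^{-1}$ by (8). We may therefore replace $\Omega_h$ by a smooth star-shaped domain and keep (20).

In the limit system, all equilibria, eigenfunctions and generalized eigenfunctions are functions of $x$ multiplied by $e(y)$. The map $(u,v)\mapsto(u,v)\,e/\int e^3$ identifies (13) with this system. Lemmas 4 and 5 now apply as before.

### Periodic solutions

In case (b) we have obtained a smooth branch of coexistence states with an algebraically simple eigenvalue that crosses the imaginary axis transversally at $i\omega$. None of the numbers $ik\omega$, $k=0,2,3,\dots$, is an eigenvalue there. The linearization generates an analytic semigroup with compact resolvent on $L^q(\Omega)^2$, where $q>n$, and the nonlinearity is smooth.

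Under these hypotheses, the Hopf theorem of Crandall and Rabinowitz [4] gives nonconstant periodic solutions for parameter values tending to the critical one. They converge to the equilibrium, uniformly in time, in a fractional power space embedded in $C^1(\bar\Omega)^2$. By Hopf's lemma the equilibrium lies in the interior of the positive cone of that space. Hence the small periodic solutions are positive. ∎

## 7. Proof of Theorem 3

Take $\Omega,\lambda,\mu,b,c$ from Theorem 2(a), so that (2) has $N$ nondegenerate coexistence states and $bc=K$. In (3), take $\alpha_1=\beta_1=1$, $\alpha_2=b$, $\beta_2=c$ and the domain $\varepsilon^{-1/2}\Omega$. Choose $\eta,\xi$ so that

$$
\pi_1(a)=\eta b_1(a)e^{-\varepsilon\lambda a},\qquad \pi_2(a)=\xi b_2(a)e^{-\varepsilon\mu a}
$$

are probability densities. They converge uniformly as $\varepsilon\to0$. (The normalization of $b_i$ used in [16] only rescales $\eta$ and $\xi$.) Substitute

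$$
u=\varepsilon e^{-\varepsilon\lambda a}w_1(a,\sqrt\varepsilon\,x),\qquad v=\varepsilon e^{-\varepsilon\mu a}w_2(a,\sqrt\varepsilon\,x).
$$

Then (3) becomes, on $\Omega$,

$$
\begin{aligned}
\varepsilon^{-1}\partial_aw_1-\Delta w_1&=w_1\big(\lambda-e^{-\varepsilon\lambda a}w_1-be^{-\varepsilon\mu a}w_2\big),\\
\varepsilon^{-1}\partial_aw_2-\Delta w_2&=w_2\big(\mu+ce^{-\varepsilon\lambda a}w_1-e^{-\varepsilon\mu a}w_2\big),
\end{aligned}
\qquad w_i(0)=\int\pi_iw_i\,da. \tag{21}
$$

**The linear problem.** Let $Y=C([0,a_m];C_0(\Omega))$, and let $\pi$ be either density. For $f\in Y$, consider mild solutions of

$$
\varepsilon^{-1}\partial_aw-\Delta w=f,\qquad w(0)=\int\pi w\,da.
$$

Duhamel's formula gives $w(0)=\mathcal Bw(0)+\varepsilon\Gamma f$. Here $\mathcal B=\int\pi(a)e^{\varepsilon a\Delta}\,da$, and $\Gamma$ is order preserving with norm at most $a_m$.

We have $\mathcal B^k=\mathbb E\,e^{\varepsilon\Sigma_k\Delta}$, where $\Sigma_k$ is a sum of $k$ independent variables with density $\pi$. The heat semigroup decays exponentially, so $\mathcal B$ has spectral radius less than $1$. Hence the solution operator $\mathcal R_\varepsilon:f\mapsto w$ exists and is order preserving. It equals $(-\Delta)^{-1}$ on functions independent of $a$. Therefore

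$$
|\mathcal R_\varepsilon f|\le(-\Delta)^{-1}\sup_a|f(a)|. \tag{22}
$$

Analyticity of the heat semigroup and Chebyshev's inequality give

$$
\|(e^{\varepsilon a\Delta}-I)\mathcal B^k\|\le C\,\mathbb E\min(1,a_m/\Sigma_k)\le C/k,
$$

uniformly for small $\varepsilon$. Also $w(0)=\mathcal B^kw(0)+O(k\varepsilon)\|f\|$. Taking $k\approx\varepsilon^{-1/2}$ and using (22), we obtain

$$
\sup_a\|w(a)-w(0)\|_\infty\le C\sqrt\varepsilon\,\|f\|.
$$

Integrating the equation over $(0,a)$ and then against $\pi$ gives

$$
\langle w\rangle=(-\Delta)^{-1}\langle f\rangle,\qquad\text{where}\quad
\langle f\rangle=\frac{\int\pi(a)\int_0^af(a')\,da'\,da}{\int a\pi(a)\,da}.
$$

Thus $\mathcal R_\varepsilon$ converges in operator norm on $Y$ to the compact operator $(-\Delta)^{-1}\langle\cdot\rangle_0$, where $\langle\cdot\rangle_0$ is formed with the limiting density.

**The nonlinear problem.** Write (21) as a fixed point equation in $Y^2$. As $\varepsilon\to0$, it converges in $C^1$ on bounded sets to an equation whose solutions are the steady states of (2). The kernel of its linearization consists of functions independent of $a$, so it is trivial at our $N$ states. The implicit function theorem gives $N$ distinct solutions of (21) that converge uniformly to them.

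For $q>n+2$, parabolic smoothing gives $\|w_i(a)\|_{W_q^{2-2/q}}\le C_\varepsilon a^{1/q-1}$. This is integrable, so the birth condition gives $w_i(0)\in W_q^{2-2/q}$. By maximal regularity, $w_i$ lies in $L^q(0,a_m;W_q^2)\cap W_q^1(0,a_m;L^q)$, with zero boundary values. This is the solution space of [16].

Finally, Kato's inequality shows that the negative part of $w_i$ satisfies

$$
(\varepsilon^{-1}\partial_a-\Delta)w_i^-\le Cw_i^-,\qquad w_i^-(0)\le\int\pi_iw_i^-\,da,
$$

with $C$ independent of $\varepsilon$. By comparison and (22), the function $\psi=\sup_aw_i^-$ satisfies $\psi\le C(-\Delta)^{-1}\psi$. Hence

$$
\|\psi\|_\infty\le C'\,|\{\psi>0\}|^{1/n}\,\|\psi\|_\infty.
$$

Since $w_i$ converges uniformly to a function that is positive in $\Omega$, we have $|\{\psi>0\}|\to0$. So $\psi=0$ for small $\varepsilon$, and both components of all $N$ solutions are nonnegative and nonzero. ∎
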